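# Kruzhkov's inequalities imply uniqueness for anisotropic degenerate parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniqueness theory for anisotropic degenerate parabolic equations, due to Chen and Perthame, adds three requirements to Kruzhkov's entropy inequalities: square integrability of a diffusive gradient, a chain rule, and a sharp lower bound on the entropy dissipation. We prove that all three follow from Kruzhkov's inequalities. Hence bounded solutions satisfying only those inequalities are unique and obey the $L^1$ comparison principle. In Euclidean space this holds for every locally Lipschitz flux $f(u)$ and every locally Lipschitz nondecreasing diffusion matrix $A(u)$, with no non-degeneracy condition. On compact Riemannian manifolds it holds for smooth coefficients of finite type, including real-analytic ones, with no geometry compatibility condition.

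## 1. Introduction

On a $d$-dimensional Riemannian manifold $M$ without boundary, consider

$$\mathcal N(u):=\partial_tu+\operatorname{div}f(x,u)-\operatorname{div}\operatorname{div}A(x,u)=0, \tag{1.1}$$

where $a=\partial_uA$ is symmetric and nonnegative. For a constant $k$ put $c(x,k)=\mathcal N(k)$. A *Kruzhkov solution* on an open subset $\Omega$ of space-time is a function $u\in L^\infty(\Omega)$ such that, for every $k\in\mathbb R$, in the sense of distributions,

$$\begin{aligned}\partial_t|u-k|&+\operatorname{div}\big[\operatorname{sgn}(u-k)(f(x,u)-f(x,k))\big]\\&-\operatorname{div}\operatorname{div}\big[\operatorname{sgn}(u-k)(A(x,u)-A(x,k))\big]+\operatorname{sgn}(u-k)\,c(x,k)\le0.\end{aligned}\tag{1.2}$$

It has initial value $u_0$ if $\operatorname{ess\,lim}_{t\downarrow0}u(t)=u_0$ in $L^1_{\rm loc}$. We ask whether $u_0$ determines $u$.

### Previous results

For $A=0$ this is Kruzhkov's theorem [Kr]. The second-order theory began with Vol'pert and Hudjaev [VH], who worked with $BV$ solutions. Uniqueness was proved for one-dimensional $BV$ solutions by Wu and Yin [WY], and for piecewise smooth solutions by Tassa [Ta]. Carrillo [Ca] proved it for bounded solutions with scalar $A$ and $\nabla A(u)\in L^2$.

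For matrix diffusion, Chen and Perthame [CP] proved well-posedness for a more demanding notion of solution. Write $a=\sum_{j=1}^r\sigma_j\otimes\sigma_j$. For coefficients independent of $x$, they require:

- **(a) Regularity.** $g_j:=\operatorname{div}\int_0^u\sigma_j(\xi)\,d\xi$ is square integrable.
- **(b) Chain rule.** $\operatorname{div}\int_0^u\psi\sigma_j\,d\xi=\psi(u)g_j$ for continuous $\psi$.
- **(c) Dissipation.** Each convex entropy $S$ is dissipated at rate at least $S''(u)|g|^2$.

Versions of (a)–(c) are assumed in the later theories of renormalized solutions [BK], variable coefficients [CK] and stochastic equations [GS, GH]. The dissipative solutions of [PS] form an equivalent class. Graf, Kunzinger and Mitrović [GKM] proved well-posedness on compact manifolds, assuming (a)–(c) and the geometry compatibility condition $c=0$.

Without (a)–(c), regularizing effects [LPT, TT] and strong initial traces [EM] are known. To my knowledge uniqueness was not, even for polynomial coefficients such as $a(u)=(1,u)\otimes(1,u)$ in the plane.

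### Results

Let $L$ be the linear operator, depending on a parameter $\xi\in\mathbb R$,

$$Lh=\partial_th+\operatorname{div}(\partial_\xi f(x,\xi)h)-\operatorname{div}\operatorname{div}(a(x,\xi)h).$$

Given a decomposition $a=\sum_{j=1}^r\sigma_j\otimes\sigma_j$, put $X_j=\sigma_j\cdot\nabla_x$. Since $L1=\partial_\xi c$, there is a vector field $X_0$ such that

$$L=\mathcal K+\partial_\xi c,\qquad \mathcal K:=X_0-\sum_{j=1}^rX_j^2 .$$

Smooth vector fields are of *finite type* if every point has a neighbourhood on which, for some $\ell$, all their iterated Lie brackets are combinations, with smooth coefficients, of brackets of length at most $\ell$. The fields themselves count as brackets of length one.

We work in either of two settings.

**(H)** $M=\mathbb R^d$ or $\mathbb T^d$, and $f,A$ are independent of $x$ and locally absolutely continuous. The $\sigma_j$ are Borel, for instance the columns of $a^{1/2}$. Here $c=0$ and $X_0=\partial_t+f'(\xi)\cdot\nabla_x$.

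**(V)** $f$ and $A$ are smooth. Near each point of $M$ there is a decomposition with smooth $\sigma_j(x,\xi)$ for which the fields $\partial_\xi,X_0,\dots,X_r$, in the variables $(t,x,\xi)$, are of finite type.

Finite type holds if the metric, $f$, $A$ and the $\sigma_j$ are real-analytic. Indeed, analytic germs form a Noetherian ring, so for some $\ell$ the brackets of length $\ell+1$ are combinations of shorter ones near a given point. Induction then handles all longer brackets.

Finite type also follows from Hörmander's condition, and therefore holds for a generic smooth flux once $A$ and smooth $\sigma_j$ are fixed. To see this, apply Thom's transversality theorem to the brackets $\partial_\xi^jX_0$, $1\le j\le 2d+1$. Rank-deficient $d\times(2d+1)$ matrices have codimension $d+2>\dim(M\times\mathbb R)$.

**Theorem 1 (uniqueness).** *Assume (H) or (V). Any two Kruzhkov solutions $u,v$ on an open set satisfy Kato's inequality $\mathcal N(\max(u,v))\le0$.*

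*Suppose in addition that $M$ is compact, or that (H) holds with $f,A$ locally Lipschitz. If $u,v$ are Kruzhkov solutions on $(0,t_*)\times M$ with initial values $u_0,v_0$, then*

$$\int_M(u(t)-v(t))^+\le\int_M(u_0-v_0)^+\qquad\text{for a.e. }t. \tag{1.3}$$

*In particular, a Kruzhkov solution is determined by its initial value.*

The bounded entropy solutions constructed in [CP] and [GKM] satisfy (1.2). Under the hypotheses of Theorem 1 they are therefore the only Kruzhkov solutions with their data.

Theorem 1 comes from a local structure theorem. For a measurable $u:\Omega\to\mathbb R$ put

$$\chi=\mathbf 1_{\{u>\xi\}},\qquad \nu=-\partial_\xi\chi=\delta(\xi-u).$$

**Theorem 2 (automatic chain rule and dissipation).** *Assume (H) or (V), with the $X_j$ defined on $\Omega\times\mathbb R$. Suppose that*

$$\mathcal K\chi=\partial_\xi m-c\nu \tag{1.4}$$

*for a Radon measure $m\ge0$ on $\Omega\times\mathbb R$. Then there is $g\in L^2_{\rm loc}(\nu;\mathbb R^r)$ such that*

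$$X_j\chi=g_j\nu\quad(1\le j\le r),\qquad m\ge|g|^2\nu. \tag{1.5}$$

*In setting (V), even if $m$ is a signed Radon measure, one has $X_j\chi=g_j\nu$, and the part of $m$ absolutely continuous with respect to $\nu$ is exactly $|g|^2\nu$.*

Since $\nu$ lives on the graph of $u$, we regard $g$ as a function on $\Omega$. For bounded $u$, testing the identity in (1.5) against $\psi(\xi)$ gives (a), locally, and (b). Testing (1.4) against $S'(\xi)$ and using the inequality in (1.5) gives (c).

I do not know whether finite type can be dropped from (V). In particular, the theorems do not cover every $C^2$ coefficient allowed in [GKM].

### Method

Theorem 2 is false for kinetic functions with values in $[0,1]$. For the heat equation, $\chi=\exp(t\Delta)\mathbf 1_{\{u_0>\xi\}}$ solves (1.4) with $m=0$. The proof must therefore use that $\chi$ is an indicator.

The first step uses the fact that higher differences of an indicator dominate its first differences. This turns a scale-critical smoothing estimate into a bound on $X_j\chi$ as a measure. The second step freezes the densities of $X_j\chi$ and $m$ with respect to $\nu$. If they violated (1.5), then $\chi$ would satisfy a diffusion equation up to a small error. This is incompatible with the sharp transition of an indicator.

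The kinetic formulation is from [LPT]. Splitting a solution into an $L^1$ part and an $L^2$ part is standard in velocity averaging, where the bound on $\partial_\xi\chi$ was exploited in [JP]. Section 4 draws on the semigroup approach to perimeter [Le] and on the freezing of polar vectors, as in [DR]. Its main outside ingredient is Kusuoka's gradient estimate. Section 5 is the doubling argument of [Kr, CP].

## 2. The kinetic equation

Let $u$ be a Kruzhkov solution, and denote the left side of (1.2) by $-2m_k$. Thus

$$-2m_k=\mathcal N(\max(u,k))-\mathcal N(\min(u,k))+\operatorname{sgn}(u-k)c(\cdot,k).$$

Taking $|k|>\|u\|_\infty$ with both signs gives $\mathcal N(u)=0$, and $m_k=0$ for such $k$. The distribution $m=m_k\,dk$ is nonnegative, hence a Radon measure. Differentiating in $k$ gives

$$-2\partial_\xi m=L(1-2\chi)+\partial_\xi\big((2\chi-1)c\big)=-2(\mathcal K\chi+c\nu).$$

So every Kruzhkov solution satisfies (1.4), with $m\ge0$ compactly supported in $\xi$.

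Below, $\lambda(\phi)=\int\phi\,d\lambda$, and $\|\lambda\|$ is the total variation of a measure $\lambda$.

## 3. Proof of Theorem 2 in setting (H)

The statement is local, so let $\Omega\subset\mathbb R^N$ be bounded, where $N=d+1$. In this section $x$ denotes the space-time variable. Put $F(\xi)=(\xi,f(\xi))$ and $b=F'$, and extend $A$ and $\sigma_j$ by zero in the time direction. Let $\sigma\in L^2_{\rm loc}$ be the matrix with columns $\sigma_j$, and put $X=\sigma^\top\nabla$. Equation (1.4) reads

$$\iint\chi\,(b\cdot\nabla\Psi+a:D^2\Psi)\,dx\,d\xi=\int\partial_\xi\Psi\,dm\qquad(\Psi\in C_c^\infty(\Omega\times\mathbb R)). \tag{3.1}$$

Write $\chi_k=\mathbf 1_{\{u>k\}}$ and $\Delta_zh=h(\cdot+z)-h$. A *cutoff* is a function $\phi\in C_c^\infty(\Omega)$ with $0\le\phi\le1$. If two nonnegative Radon measures satisfy $\lambda(\phi^2)\le\lambda'(\phi)$ for all cutoffs, then $\lambda\le\lambda'$ on open sets, hence on all Borel sets.

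By (3.1), for $\phi\in C_c^\infty(\Omega)$ the $\xi$-marginal of $\phi m$ has a locally integrable derivative. It is therefore a continuous function $k\mapsto m_k(\phi)$. By positivity each $m_k$ is a Radon measure, and $m=m_k\,dk$. For $k\le l$ and $u_{k,l}=\min(\max(u,k),l)$, integration over $[k,l]$ gives

$$\operatorname{div}F(u_{k,l})-D^2:A(u_{k,l})=m_l-m_k. \tag{3.2}$$

Disintegrate $\nu=\nu_k\,dk+\nu^s$, where $\nu^s$ is carried by $\Omega\times Z$ for a Lebesgue null set $Z$. Lebesgue differentiation, applied to a countable dense family of test functions, shows that for a.e. $k$

$$\frac1\delta\int_{\Omega\times[k,k+\delta]}\phi\,d\nu\longrightarrow\nu_k(\phi)\quad\text{as }\delta\downarrow0,\ \text{for all }\phi\in C_c(\Omega). \tag{3.3}$$

### 3.1. Uniform multiplier estimates

Call $P=(P_1,\dots,P_n)$, with $n\le N(N+3)/2$, *admissible* if

$$P_j(\zeta)=i\,y_j\cdot\zeta+B_j\zeta\cdot\zeta,\qquad y_j\in\mathbb R^N,\quad B_j=B_j^\top\ge0 .$$

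Thus $P_j(D)=y_j\cdot\nabla-B_j:D^2$. Define

$$Q(\zeta)=\sum_j\big((y_j\cdot\zeta)^2+B_j\zeta\cdot\zeta\big),\qquad |z|_P=\sup\{z\cdot\zeta:Q(\zeta)\le1\}\in[0,\infty].$$

Then

$$Q\le|P|^2+\sqrt n\,|P|. \tag{3.4}$$

If a Fourier multiplier $S(D)$ is convolution with a finite measure, $\|S\|_*$ denotes the total variation of that measure. The constants in the next two lemmas do not depend on $P$.

**Lemma 3.** *For $\Phi\in C_c^\infty(\mathbb C^n)$, an integer $s\ge0$ and $|z|_P<\infty$,*

$$\|(z\cdot\zeta)^s\,\Phi(P(\zeta))\|_*\le C(\Phi,s,N)\,|z|_P^s .$$

*Proof.* The case $Q=0$ is trivial. Otherwise write $Q(\zeta)=|R\zeta|^2$ with $R:\mathbb R^N\to\mathbb R^{N'}$ onto. Both $y_j\cdot\zeta$ and $B_j\zeta$ vanish on $\ker R$. Hence $P=\tilde P\circ R$, where $\tilde P$ has the same form and its associated quadratic form is $|\cdot|^2$. In particular, the coefficients of $\tilde P$ are bounded by $1$. Also $z=R^\top\tilde z$ with $|\tilde z|=|z|_P$.

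By (3.4), $\Phi\circ\tilde P$ is supported in a fixed ball, and each of its derivatives is uniformly bounded. So the convolution kernel of $(\tilde z\cdot\tilde\zeta)^s\Phi(\tilde P(\tilde\zeta))$ has $L^1$ norm at most $C|\tilde z|^s$. Push this kernel forward by $R^\top$. ∎

Fix $\Phi_0\in C_c^\infty(\mathbb R)$ with $0\le\Phi_0\le1$ and $\Phi_0=1$ on $[-1,1]$.

**Lemma 4.** *Let $S=1-\Phi_0(|P|)$, or $S=(\exp(iz\cdot\zeta)-1)^3$ with $|z|_P\le1$. Suppose that $v\in L^2(\mathbb R^N)$, $|v|\le1$, and*

$$P_j(D)v=\lambda_j+(1+|P|)(D)\rho_j\qquad(1\le j\le n),$$

*with finite measures $\lambda_j$ and $\rho_j\in L^2$. Then*

$$\|S(D)v\|_2^2\le C\sum_j\big(\|\lambda_j\|+\|\rho_j\|_2^2\big).$$

*Proof.* In both cases $\|S\|_*\le C$ and, by (3.4), $|S|\le C\min(1,|P|^{3/2})$. Put $S_j=S\overline{P_j}/|P|^2$, with $S_j=0$ where $P=0$. Then $S=\sum_jS_jP_j$ and $(1+|P|)|S_j|\le C$.

We claim that $\|S_j\|_*\le C$. Choose $\vartheta\in C_c^\infty((1/2,2))$ with $\sum_{q\in\mathbb Z}\vartheta(2^{-q}t)=1$ for $t>0$. With $\Phi_j(w)=\vartheta(|w|)\overline{w_j}/|w|^2$ we have

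$$S_j=\sum_{q\in\mathbb Z}2^{-q}\,S\,\Phi_j(2^{-q}P).$$

Since $2^{-q}P$ is admissible, Lemma 3 bounds the terms with $q\ge0$ by $C2^{-q}$. For the first choice of $S$, the terms with $q<0$ vanish. For the second choice, $S$ is $(iz\cdot\zeta)^3$ times the symbol of a probability measure, and $|z|_{2^{-q}P}\le2^{q/2}$ for $q<0$. Lemma 3 then bounds these terms by $C2^{-q}2^{3q/2}$. The series converges, which proves the claim.

Thus $S(D)v=h_1+h_2$, where $h_1=\sum_jS_j(D)\lambda_j$ has total variation at most $C\sum\|\lambda_j\|$, and $\|h_2\|_2\le C\sum\|\rho_j\|_2$. The measure $h_1$ is a difference of $L^2$ functions, so it is a function. Since $|S(D)v|\le C$,

$$\|S(D)v\|_2^2\le C\|h_1\|_1+\|S(D)v\|_2\|h_2\|_2 .$$

Young's inequality finishes the proof. ∎

### 3.2. The chain rule

Let $G_k=\sigma(k)^\top\nabla\chi_k$, a distribution on $\Omega$. It vanishes if $\sigma(k)=0$. Call $k$ *regular* if $\sigma(k)\ne0$, (3.3) holds, and $k$ is a Lebesgue point of $b$ and an $L^2$-Lebesgue point of $\sigma$. Almost every $k$ with $\sigma(k)\neq0$ is regular.

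Fix a regular $k$, a number $\theta>0$ and a cutoff $\phi$. Put

$$v=\phi\chi_k,\qquad I=[k,k+\delta].$$

The symbols $O$ and $o$ refer to $\delta\downarrow0$ and may depend on all fixed data. Constants $C$ depend only on $N$ and $r$.

For $l\in I$ define

$$p_l(\zeta)=\theta^2\delta\,\big[\,i(F(l)-F(k))\cdot\zeta+(A(l)-A(k))\zeta\cdot\zeta\,\big].$$

These polynomials form a compact set in a finite-dimensional real vector space. Choose among them a basis $P_j=p_{l_j}$, $1\le j\le n$, of their span whose determinant has maximal absolute value (Auerbach's construction). By Cramer's rule,

$$p_l=\sum_j\tau_j(l)P_j,\qquad|\tau_j(l)|\le1 .$$

This choice replaces any non-degeneracy assumption. The family $P$ is admissible, and

$$\theta^2\delta\int_I|\sigma^\top\zeta|^2\,dl\le Q(\zeta),\qquad\theta^2\delta\,|F(l)-F(k)|_P\le n,\qquad|y_j|+|B_j|=O(\delta^2). \tag{3.5}$$

**Lemma 5.** *For multipliers $S=S_\delta$ as in Lemma 4,*

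$$\limsup_{\delta\downarrow0}\delta^{-1}\|S(D)v\|_2^2\le C(\nu_k+\theta^2m_k)(\phi).$$

*Proof.* Multiplying (3.2), with $l=l_j$, by $\theta^2\delta$ gives

$$\sum_iP_i(D)\,\tau_i(u_{k,l_j})=\theta^2\delta\,(m_{l_j}-m_k).$$

We have $\tau_i(k)=0$ and $\tau_i(l_j)=\mathbf 1_{i=j}$. Hence $\tau_i(u_{k,l_j})=\mathbf 1_{i=j}\chi_k-h_{ij}$ with $|h_{ij}|\le2\cdot\mathbf 1_{\{u\in I\}}$, and

$$P_j(D)\chi_k=\sum_iP_i(D)h_{ij}+\theta^2\delta\,(m_{l_j}-m_k).$$

Multiply this identity by $\phi$. For $|h|\le2$ the commutator is

$$P_i(D)(\phi h)-\phi P_i(D)h=h\,(y_i\cdot\nabla\phi+B_i:D^2\phi)-2\operatorname{div}(hB_i\nabla\phi).$$

By (3.5) and $|B_i\zeta|\le|B_i|^{1/2}|P(\zeta)|^{1/2}$, it equals $(1+|P|)(D)\rho$ for some $\rho$ with $\|\rho\|_2=O(\delta)$. So Lemma 4 applies with $\lambda_j=\theta^2\delta\,\phi\,(m_{l_j}-m_k)$ and

$$\|\rho_j\|_2^2\le C\int_{\{u\in I\}}\phi\,dx+O(\delta^2).$$

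Now use (3.3) and the continuity of $l\mapsto m_l(\phi)$. ∎

**Lemma 6.** *For a.e. $k$, $G_k$ is a Radon measure, $G_k\ll\nu_k$, and for all cutoffs $\phi$*

$$\big(|G_k|(\phi)\big)^2\le C\,\nu_k(\phi)\,m_k(\phi). \tag{3.6}$$

*Proof.* Let $k$ be regular, let $e\in\mathbb R^r$ be a unit vector, and put $z=\theta\int_I\sigma e\,dl$. Cauchy–Schwarz and (3.5) give $|z|_P\le1$. Also $z/\delta\to\theta\sigma(k)e$.

If $s_0,\dots,s_3\in\{0,1\}$, then $|s_3-3s_2+3s_1-s_0|\ge|s_2-s_1|$. Thus $|\Delta_z^3\chi_k|\ge|\Delta_z\chi_k(\cdot+z)|$. Since $z=O(\delta)$,

$$\|\phi\,\Delta_z\chi_k\|_2\le\|\Delta_z^3v\|_2+O(\delta).$$

Moreover $|\Delta_z\chi_k|^2=|\Delta_z\chi_k|$. Lemma 5 therefore gives

$$\limsup_{\delta\downarrow0}\frac1\delta\int\phi^2|\Delta_z\chi_k|\,dx\le C(\nu_k+\theta^2m_k)(\phi).$$

As $\delta^{-1}\Delta_z\chi_k\to\theta\,e\cdot G_k$ in distributions, $G_k$ is a measure and

$$|G_k|\le C(\theta^{-1}\nu_k+\theta\, m_k)\qquad\text{for every }\theta>0.$$

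Letting $\theta\to0$ on compact $\nu_k$-null sets gives $G_k\ll\nu_k$. Integrating $\phi$ and optimizing in $\theta$ gives (3.6). ∎

It follows that $X\chi=G_k\,dk$ is a Radon measure, absolutely continuous with respect to $\nu_k\,dk$. Hence there is $g\in L^1_{\rm loc}(\nu;\mathbb R^r)$ with

$$X\chi=g\nu,\qquad g=0\ \ \nu^s\text{-a.e.},\qquad G_k=g\nu_k\ \text{ for a.e. }k.$$

### 3.3. The sharp dissipation bound

The next lemma gives $m\ge|g|^2\nu$, hence also $g\in L^2_{\rm loc}(\nu)$. It completes the proof in setting (H).

**Lemma 7.** *For a.e. $k$, $m_k\ge|g|^2\nu_k$.*

*Proof.* Fix $e\in\mathbb R^r$ and $\mu\ge0$ with $\mu|e|^2<1$. Constants $C_*$ may depend on $N$, $r$ and, continuously, on $(e,\mu)$. Put $Y=(\sigma e)\cdot\nabla$, and define the error measures

$$\alpha=(\partial_\xi+Y)\chi=(e\cdot g-1)\nu,\qquad\alpha_k=(e\cdot g-1)\nu_k,\qquad\beta_k=m_k-\mu\,e\cdot G_k .$$

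We shall prove that, for a.e. regular $k$ and all $K>0$,

$$K\,|e\cdot g|\,\nu_k\le C(\nu_k+m_k)+C_*K^2\big(|\alpha_k|+|\beta_k|\big). \tag{3.7}$$

*Step 0: (3.7) implies the lemma.* Let $\bar m$ be the density of the part of $m_k$ that is absolutely continuous with respect to $\nu_k$. For a.e. regular $k$ and at $\nu_k$-a.e. point,

$$K|e\cdot g|\le C(1+\bar m)+C_*K^2\big(|e\cdot g-1|+|\bar m-\mu\,e\cdot g|\big)$$

holds for all rational $(K,e,\mu)$ in the permitted range. By continuity it holds for all real ones in that range. If $\bar m<|g|^2$ at such a point, we may take $e=g/|g|^2$ and $\mu=\bar m$. This gives $K\le C(1+\bar m)$ for every $K$, which is absurd. Levels with $\sigma(k)=0$ have $G_k=0$ and need no argument.

*Step 1: choice of level and test function.* By (3.6), the function $l\mapsto|\beta_l|(\phi)$ is locally square integrable. So for a.e. regular $k$ and all cutoffs $\phi$,

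$$\frac1\delta\int_{\Omega\times I}\phi\,d|\alpha|\to|\alpha_k|(\phi),\qquad\frac1\delta\int_I\big(|\beta_l|(\phi)\big)^2dl\to\big(|\beta_k|(\phi)\big)^2. \tag{3.8}$$

Fix such a $k$ with $G_k=g\nu_k$. Fix a cutoff $\phi$, and a cutoff $\phi_1$ equal to $1$ near $\operatorname{supp}\phi$. Use the construction of §3.2 with $\theta=1$.

Choose $\varepsilon=\varepsilon(\delta)>0$ so small that $\|v-\exp(\varepsilon\Delta)v\|_2\le\delta$. Put

$$T(\zeta)=\Phi_0(|P(\zeta)|)\exp(-\varepsilon|\zeta|^2),\qquad w=T(D)v,\qquad W=\phi w\in C_c^\infty(\Omega).$$

The symbol $T$ is even and $0\le T\le1$. Lemma 5 gives

$$\limsup_{\delta\downarrow0}\delta^{-1}\|v-w\|_2^2\le C(\nu_k+m_k)(\phi). \tag{3.9}$$

Lemma 3 gives $|(z\cdot\nabla)^sw|\le C|z|_P^s$ for $s=0,1,2$. Consequently $|W|\le C\phi$, and

$$\begin{aligned}|z\cdot\nabla W|&\le C|z|_P\,\phi+O(|z|)\,\phi_1,\\ |(z\cdot\nabla)^2W|&\le C|z|_P^2\,\phi+O(|z||z|_P+|z|^2)\,\phi_1.\end{aligned}\tag{3.10}$$

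Let $\kappa(l)^2=\sum_j|\sigma_j(l)|_P^2$. In the notation of Lemma 3, the first inequality in (3.5) says that $\sigma=R^\top\tilde\sigma$ a.e. on $I$, with $\delta\int_I\tilde\sigma\tilde\sigma^\top dl\le\mathrm{Id}$. Taking the trace, and using $\int_I|\sigma|^2=O(\delta)$, we get

$$\int_I\kappa^2\le\frac N\delta,\qquad\int_I\kappa\le\sqrt N,\qquad\int_I\kappa|\sigma|=O(1). \tag{3.11}$$

Fix once and for all $\psi_0\in C_c^\infty((0,1))$ with $\psi_0\ge0$ and $\int\psi_0=1$. Put

$$\psi(l)=\psi_0\Big(\frac{l-k}\delta\Big),\qquad\gamma(l)=\int_k^l\sigma e\,ds=O(\delta),\qquad\Psi(x,l)=\psi(l)\,W(x-\gamma(l)).$$

We may use $\Psi$ in (3.1). Indeed, $\gamma$ can be approximated in $W^{1,2}(I)$ by smooth curves, and the measures $m_l$ are locally uniformly bounded. We have $\partial_l\Psi=(\psi'W-\psi YW)(x-\gamma(l))$.

Substitute $m_l=\mu Y\chi_l+\beta_l$ and integrate by parts in $x$. With $\tilde\chi(x,l)=\chi_l(x+\gamma(l))$, the result is

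$$\int_I\!\int\tilde\chi\,\mathcal L_lW\,dx\,dl=\int_I\!\int\partial_l\Psi\,d\beta_l\,dl, \tag{3.12}$$

where

$$\mathcal L_l=\psi\,b\cdot\nabla+\mu\psi'Y+\psi\,(a:D^2-\mu Y^2).$$

*Step 2: the right side of (3.12).* By (3.10) and $\gamma=O(\delta)$,

$$|\partial_l\Psi(x,l)|\le C_*(\delta^{-1}+\kappa)\,\phi(x)+O(1+\delta\kappa+|\sigma|)\,\phi_1(x).$$

In $L^2(I)$, the first coefficient has norm at most $C_*\delta^{-1/2}$ and the second has norm $O(\delta^{1/2})$. By Cauchy–Schwarz and (3.8), the right side of (3.12) has absolute value at most $C_*|\beta_k|(\phi)+o(1)$.

*Step 3: replacing $\tilde\chi$ by $\chi_k$.* Put $\Lambda(x,l)=\int_l^{k+\delta}\mathcal L_sW(x)\,ds$ for $l\in I$. Its flux coefficient is

$$\int_l^{k+\delta}\psi b\,ds=-\psi(l)(F(l)-F(k))-\int_l^{k+\delta}\psi'(s)(F(s)-F(k))\,ds.$$

This vector has Euclidean norm $O(\delta)$ and, by (3.5), $|\cdot|_P$-norm at most $C/\delta$. Estimating the other terms by (3.10) and (3.11), we obtain

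$$|\Lambda(x-\gamma(l),l)|\le C_*\delta^{-1}\phi(x)+O(1)\,\phi_1(x).$$

Test $\alpha=(\partial_l+Y)\chi$ against $\eta(l)\Lambda(x-\gamma(l),l)$, extended by zero outside $I$. Here $\eta$ is smooth and increases from $0$ to $1$ on a short interval just to the right of $k$. This test function is smooth in $x$ and absolutely continuous in $l$, so it is allowed by mollification. Note that

$$(\partial_l+Y)\big[\Lambda(x-\gamma(l),l)\big]=-(\mathcal L_lW)(x-\gamma(l)).$$

Shrink the short interval to $k$. Since $\tilde\chi(\cdot,l)\to\chi_k$ in $L^1_{\rm loc}$ as $l\downarrow k$, we get

$$\int_I\!\int(\tilde\chi-\chi_k)\,\mathcal L_lW\,dx\,dl=\int_{\Omega\times(k,k+\delta]}\Lambda(x-\gamma(l),l)\,d\alpha .$$

By (3.8), this has absolute value at most $C_*|\alpha_k|(\phi)+o(1)$.

*Step 4: the main term.* We have $\int_I\mathcal L_l\,dl=V\cdot\nabla+B:D^2$, where

$$V=\int_I(\psi b+\mu\psi'\sigma e)\,dl,\qquad B=\int_I\psi\,(a-\mu\,\sigma e\otimes\sigma e)\,dl.$$

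Here $B=O(\delta)$. Also $V=o(1)$, because $\int\psi'=0$ and $k$ is a Lebesgue point of $\sigma$. The product rule gives

$$\begin{aligned}\int\chi_k(V\cdot\nabla+B:D^2)W={}&\int v\,(V\cdot\nabla+B:D^2)w\\&+\int\chi_kw\,(V\cdot\nabla\phi+B:D^2\phi)+2\int\chi_k\nabla\phi\cdot B\nabla w .\end{aligned}$$

The second integral on the right is $o(1)$. For the third, (3.11) shows that $B\nabla w$ is bounded in $L^\infty$. It tends to zero in distributions, since $w$ is bounded and $B\to0$. Hence it tends to zero weak-$*$, and the third integral is also $o(1)$.

Apply Plancherel's theorem to the first integral. The first-order term drops out because $T|\hat v|^2$ is even, leaving $-\int(B\zeta\cdot\zeta)\,T|\hat v|^2d\zeta$. Moreover $B\ge(1-\mu|e|^2)\int_I\psi a\,dl$. Define

$$\mathcal E=\int_I\psi(l)\int|\sigma(l)^\top\zeta|^2\,T|\hat v|^2\,d\zeta\,dl .$$

Combining (3.12) with Steps 2 and 3 yields

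$$\limsup_{\delta\downarrow0}\mathcal E\le C_*\big(|\alpha_k|+|\beta_k|\big)(\phi). \tag{3.13}$$

*Step 5: a lower bound for $\mathcal E$.* Let $z=K\int_I\psi\,\sigma e\,dl$. Then $z/\delta\to K\sigma(k)e$, and

$$(z\cdot\zeta)^2\le K^2|e|^2\,\delta\int_I\psi\,|\sigma^\top\zeta|^2dl.$$

Since $T^2\le T$,

$$\|\Delta_zv\|_2^2\le2\|\Delta_zw\|_2^2+8\|v-w\|_2^2\le2K^2|e|^2\delta\,\mathcal E+8\|v-w\|_2^2 .$$

On the other hand, $\|\Delta_zv\|_2=\|\phi\Delta_z\chi_k\|_2+O(\delta)$ and $|\Delta_z\chi_k|^2=|\Delta_z\chi_k|$. Lower semicontinuity of the total variation gives

$$\liminf_{\delta\downarrow0}\delta^{-1}\|\Delta_zv\|_2^2\ge K\,|e\cdot G_k|(\phi^2).$$

With (3.9) and (3.13), we conclude that

$$K|e\cdot G_k|(\phi^2)\le C(\nu_k+m_k)(\phi)+C_*K^2\big(|\alpha_k|+|\beta_k|\big)(\phi).$$

The cutoff $\phi$ was arbitrary, so (3.7) follows. ∎

## 4. Proof of Theorem 2 in setting (V)

We prove two general facts about indicator functions. We use the following special case of a theorem of Kusuoka [Ku], which is also stated in [CLL, §4].

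**Kusuoka's estimate.** *Let $V_0,\dots,V_p$ be vector fields on a Euclidean space with coefficients in $C_b^\infty$. Suppose that the $C_b^\infty$-module generated by $V_1,\dots,V_p$ and all brackets of $V_0,\dots,V_p$ of length at least two is finitely generated (the UFG condition). Let $\mathsf P_t$ be the diffusion semigroup generated by $\mathcal G=V_0+\sum_{j\ge1}V_j^2$. Then, for $i,j\ge1$, integers $s,s'\ge0$, $0<t\le1$ and $h\in C_c^\infty$,*

$$\|V_i^s\,\mathsf P_t\,V_j^{s'}h\|_{L^1}\le C_{s,s'}\,t^{-(s+s')/2}\|h\|_{L^1}. \tag{4.1}$$

The adjoint of $\mathsf P_t$ is a Feynman–Kac semigroup with $C_b^\infty$ coefficients, and it preserves $C_b^\infty$. So $\mathsf P_t$ acts on compactly supported distributions, with $\partial_t\mathsf P_t=\mathsf P_t\mathcal G$. By mollification, (4.1) extends to compactly supported measures with the total variation norm.

In the next two statements, $Y_0,\dots,Y_p$ are smooth fields of finite type on an open set $U\subset\mathbb R^n$. The function $\chi:U\to\{0,1\}$ is measurable and satisfies

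$$Y_0\chi+\sum_{j=1}^pY_j^2\chi=\sum_{j=1}^pY_jq_j+q_0 \tag{4.2}$$

for signed Radon measures $q_0,\dots,q_p$.

**Lemma 8.** *The distributions $Y_1\chi,\dots,Y_p\chi$ are Radon measures. Each point has a neighbourhood on which, for some $C$,*

$$\sum_{j=1}^p|Y_j\chi|\le C\sum_{j=1}^p|q_j|.$$

Note that $q_0$ does not appear in the bound.

*Proof. Step 1: reduction to the UFG condition.* Choose a smooth $\eta$ equal to $1$ on a neighbourhood $U_0$ of the given point, with compact support in a neighbourhood from the definition of finite type. Add a variable $s\in\mathbb R$, put $\varrho=(2+\sin s)^{1/2}$, and define on $\mathbb R^{n+1}$

$$V_0=\varrho^2\eta Y_0,\qquad V_j=\varrho\eta Y_j\ \ (1\le j\le p),\qquad V_{p+1}=\partial_s .$$

Let $\mathfrak M$ be the module in the UFG condition. It contains $[\partial_s,V_0]=(\cos s)\eta Y_0$ and $[\partial_s,[\partial_s,V_0]]=-(\sin s)\eta Y_0$, hence also $\eta Y_0$. So $\mathfrak M$ is the smallest $C_b^\infty$-module closed under brackets that contains $\partial_s,\eta Y_0,\dots,\eta Y_p$.

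For a word $J$, let $Y_J$ be the corresponding iterated bracket and put $W_J=\eta^{|J|}Y_J$. Then

$$[\eta Y_i,W_J]=W_{(i,J)}+|J|(Y_i\eta)W_J-\eta^{|J|-1}(Y_J\eta)\,\eta Y_i .$$

By induction, $\mathfrak M$ is generated by $\partial_s$ and the $W_J$. By finite type, the $W_J$ with $|J|\le\ell$ suffice. Thus (4.1) holds for these fields.

Regard $\chi$ as independent of $s$. On $U_0\times\mathbb R$ we have $\mathcal G\chi=\sum_{j\ge1}V_j\tilde q_j+\tilde q_0$, where

$$\tilde q_0=\varrho^2q_0\otimes ds,\qquad\tilde q_j=\varrho\, q_j\otimes ds\ \ (1\le j\le p),\qquad\tilde q_{p+1}=0.$$

It suffices to prove $|V_i\chi|\le C\sum_{j\ge1}|\tilde q_j|$ there, for $i\geq 1$.

*Step 2: second differences.* Let $0\le\phi\in C_c^\infty(U_0\times\mathbb R)$ and $v=\phi\chi$. By the product rule, $\mathcal Gv$ is the sum of $\sum_{j\ge1}V_j(\phi\tilde q_j+2\chi V_j\phi)$ and a finite measure.

Approximate each $2\chi V_j\phi$ in $L^1$ by a test function, and absorb $V_j$ of that test function into the finite measure. For any $\varepsilon>0$ this gives compactly supported measures $\lambda_j$ with

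$$\mathcal Gv=\sum_{j\ge1}V_j\lambda_j+\lambda_0,\qquad\Lambda:=\sum_{j\ge1}\|\lambda_j\|\le\sum_{j\ge1}|\tilde q_j|(\phi)+\varepsilon .$$

Integrate $\partial_t\mathsf P_tv=\mathsf P_t\mathcal Gv$ over $(0,t)$ and over $(t,1)$, and apply (4.1). As $t\downarrow0$,

$$\|v-\mathsf P_tv\|\le C\Lambda t^{1/2}+O(t),\qquad\|V_i^2\mathsf P_tv\|\le C\Lambda t^{-1/2}+O(\log(1/t)).$$

Here $C$ is independent of $\phi$ and $\varepsilon$.

Let $\Delta_hw=w\circ\exp(hV_i)-w$. For $0<h\le1$ we have $\|\Delta_h^2w\|\le C\|w\|$ and $\|\Delta_h^2w\|\le Ch^2\|V_i^2w\|$. Apply the first bound to $v-\mathsf P_{h^2}v$ and the second to $\mathsf P_{h^2}v$. This gives

$$\limsup_{h\downarrow0}h^{-1}\|\Delta_h^2v\|_{L^1}\le C\Lambda .$$

*Step 3: first differences.* Taylor expansion of $\phi$ gives, in $L^1$,

$$\Delta_h^2v-\phi\Delta_h^2\chi=2h(V_i\phi)\,(\Delta_h\chi)\circ\exp(hV_i)+O(h^2)=o(h).$$

Since $\chi$ is an indicator, $|\Delta_h\chi|\le|\Delta_h^2\chi|$. Therefore $\limsup h^{-1}\int\phi|\Delta_h\chi|\le C\Lambda$. Let $\varepsilon\to0$, and use that $h^{-1}\Delta_h\chi\to V_i\chi$ in distributions. ∎

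The lemma improves itself to an identity.

**Proposition 9.** *Write $(Y_1\chi,\dots,Y_p\chi)=\mathbf n\,\Pi$ with $\Pi\ge0$ and $|\mathbf n|=1$. Write $(q_1,\dots,q_p)=\mathbf q\,\Pi+q^s$ with $q^s\perp\Pi$. Then $\mathbf q\cdot\mathbf n=1$ holds $\Pi$-almost everywhere.*

*Proof.* Call a measure *negligible at $z_0$* if its variation on $B_\rho(z_0)$ is $o(\Pi(B_\rho(z_0)))$ as $\rho\downarrow0$. By Besicovitch's differentiation theorem, for $\Pi$-a.e. $z_0\in\operatorname{supp}\Pi$ the measures

$$Y_j\chi-\mathbf n_j(z_0)\Pi\qquad\text{and}\qquad q_j-\mathbf q_j(z_0)\Pi$$

are negligible at $z_0$. Fix such a point, and let $\mathbf n,\mathbf q$ now denote the values there. Put

$$E=\sum_{j\geq1}\mathbf n_jY_j,\qquad E'=\sum_{j\geq1}(\mathbf q_j-\mathbf n_j)Y_j,\qquad\lambda=\mathbf q\cdot\mathbf n-1 .$$

Up to negligible measures,

$$Y_j\chi=\mathbf n_jE\chi,\qquad q_j-Y_j\chi=(\mathbf q_j-\mathbf n_j)E\chi,\qquad E'\chi=\lambda E\chi .$$

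Write $\approx$ for equality up to a Radon measure plus terms $Y_j\mu_j$, $j\ge1$, with $\mu_j$ negligible. The relations above and (4.2) give

$$Y_0\chi\approx E'E\chi=[E',E]\chi+EE'\chi\approx[E',E]\chi+\lambda E^2\chi\approx[E',E]\chi+\lambda\sum_{j\ge1}Y_j^2\chi .$$

Suppose that $\lambda\ne0$, and put $\tilde Y_0=\lambda^{-1}([E',E]-Y_0)$. Then

$$\tilde Y_0\chi+\sum_{j\ge1}Y_j^2\chi\approx0.$$

The fields $\tilde Y_0,Y_1,\dots,Y_p$ generate the same Lie algebra as the original ones, so they are of finite type. Lemma 8, applied to this new equation, shows that $\Pi$ itself is negligible at $z_0$. This is absurd, so $\lambda=0$. ∎

*Proof of Theorem 2 under (V).* Work in a chart, and allow $m$ to be signed. Since $\partial_\xi\chi=-\nu$, equation (1.4) becomes

$$-X_0\chi+\sum_{j=1}^rX_j^2\chi+\partial_\xi^2\chi=-\partial_\xi(m+\nu)+c\nu .$$

This is (4.2) for the fields $-X_0,X_1,\dots,X_r,\partial_\xi$, with $q_1=\dots=q_r=0$ and $q_{r+1}=-(m+\nu)$. By Lemma 8 we may write

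$$(X_1\chi,\dots,X_r\chi)=\mathbf n'\Pi,\qquad\nu=\vartheta\Pi,\qquad m=\bar m\Pi+m^s,$$

where $|\mathbf n'|^2+\vartheta^2=1$ and $m^s\perp\Pi$.

Proposition 9 gives $(\bar m+\vartheta)\vartheta=1$. Hence $\vartheta>0$ and $\bar m\vartheta=|\mathbf n'|^2$, $\Pi$-almost everywhere. With $g=\mathbf n'/\vartheta$ we obtain

$$X_j\chi=g_j\nu,\qquad m=|g|^2\nu+m^s,\qquad m^s\perp\nu .$$

In particular $g\in L^2_{\rm loc}(\nu)$. If $m\ge0$, then $m^s\ge0$. ∎

## 5. Proof of Theorem 1

Kato's inequality is local. Work in a chart, and let $x,y\in\mathbb R^N$ denote space-time variables. Adjoints are taken with respect to Lebesgue measure in the chart. By Section 2 and Theorem 2, both $u$ and $v$ satisfy (1.4) and (1.5). Put

$$\chi=\mathbf 1_{\{u(x)>\xi\}},\qquad\bar\chi=\mathbf 1_{\{v(y)\le\eta\}},$$

$$\mathbb X_j=X_j(x,\xi)\cdot\nabla_x+X_j(y,\eta)\cdot\nabla_y,\qquad\mathbb K=\mathbb X_0-\sum_{j\ge1}\mathbb X_j^2 .$$

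As tensor products of distributions,

$$\mathbb K(\chi\otimes\bar\chi)=(\partial_\xi m_u-c\nu_u)\otimes\bar\chi-\chi\otimes(\partial_\eta m_v-c\nu_v)+2\,g_u(x)\cdot g_v(y)\,\nu_u\otimes\nu_v .$$

This also makes sense in setting (H), where the coefficients are locally integrable and independent of $x,y$.

Test this identity against $\Phi(x,y)\omega_\delta(\xi-\eta)$, where $0\le\Phi\in C_c^\infty$ and $\omega_\delta\geq0$ is a mollifier supported in $(0,\delta)$. Because $u,v$ are bounded, only a compact set of $(\xi,\eta)$ contributes.

The operator $\partial_\xi+\partial_\eta$ annihilates the test function. So the terms not containing $c$ act on it as

$$-m_u\otimes\nu_v-\nu_u\otimes m_v+2g_u\cdot g_v\,\nu_u\otimes\nu_v\ \le\ -|g_u-g_v|^2\,\nu_u\otimes\nu_v\ \le\ 0 .$$

The terms containing $c$ contribute

$$-\iint\Phi\,\big(c(x,u(x))-c(y,v(y))\big)\Big(\int_{-\infty}^{u(x)-v(y)}\omega_\delta\Big)\,dx\,dy.$$

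Let $\delta\to0$. In setting (H) this uses continuity of translations in $L^1_{\rm loc}$ for $f'$ and $a$, and in $L^2_{\rm loc}$ for $\sigma$. With $\eta=\xi$ in $\mathbb K$, we obtain

$$\iiint\chi(x,\xi)\bar\chi(y,\xi)\,\mathbb K^*\Phi\,dx\,dy\,d\xi\le-\iint_{\{u(x)>v(y)\}}\big(c(x,u(x))-c(y,v(y))\big)\Phi\,dx\,dy. \tag{5.1}$$

Now take $\Phi=\varphi(x)\rho_\varepsilon(x-y)$, with $0\le\varphi\in C_c^\infty$ and $\rho_\varepsilon$ a standard mollifier. In setting (H), $\mathbb K^*\Phi=\rho_\varepsilon(x-y)\,\mathcal K^*\varphi(x)$.

In setting (V), the fields $\mathbb X_j$ are tangent to the diagonal $x=y$. In the variables $(x,(x-y)/\varepsilon)$, their coefficients and all derivatives are therefore bounded on $\operatorname{supp}\Phi$, uniformly in $\varepsilon$. Hence

$$|\mathbb K^*\Phi|\le C\varepsilon^{-N}\mathbf 1_{\{|x-y|\le\varepsilon\}}.$$

Also $\int\mathbb K^*\Phi\,dy=\mathcal K^*\varphi(x)$, because $\mathbb K=\mathcal K$ on functions of $x$ alone.

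In both settings, $L^1$-continuity of translations shows that the left side of (5.1) tends to $\iint\chi\bar\chi\,\mathcal K^*\varphi\,dx\,d\xi$ as $\varepsilon\to0$. On the right side,

$$\mathbf 1_{\{u(x)>v(y)\}}\big(c(x,u(x))-c(y,v(y))\big)=\int\partial_\xi c(x,\xi)\,\chi(x,\xi)\bar\chi(y,\xi)\,d\xi+O(|x-y|).$$

Since $L=\mathcal K+\partial_\xi c$, we conclude that $\int L(\chi\bar\chi)\,d\xi\le0$. As $\chi\bar\chi=\mathbf 1_{\{v\le\xi<u\}}$, this says

$$\mathcal N(\max(u,v))-\mathcal N(v)\le0. \tag{5.2}$$

Because $\mathcal N(v)=0$, this is Kato's inequality.

If $M$ is compact, testing (5.2) against functions of $t$ alone gives (1.3).

If $M=\mathbb R^d$ and $f,A$ are locally Lipschitz, the flux and diffusion differences in (5.2) are bounded by $C(u-v)^+$. For $R\ge1$, the spatial weight $w_R(x)=\exp(-\sqrt{1+|x|^2}/R)$ satisfies $|\nabla w_R|+|D^2w_R|\le Cw_R/R$. Gronwall's inequality gives

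$$\int(u(t)-v(t))^+w_R\le\exp(Ct/R)\int(u_0-v_0)^+w_R .$$

Letting $R\to\infty$ proves (1.3). ∎

## References

- [BK] M. Bendahmane, K. H. Karlsen, Renormalized entropy solutions for quasi-linear anisotropic degenerate parabolic equations, *SIAM J. Math. Anal.* 36 (2004).
- [Ca] J. Carrillo, Entropy solutions for nonlinear degenerate problems, *Arch. Ration. Mech. Anal.* 147 (1999).
- [CK] G.-Q. Chen, K. H. Karlsen, Quasilinear anisotropic degenerate parabolic equations with time-space dependent diffusion coefficients, *Commun. Pure Appl. Anal.* 4 (2005).
- [CP] G.-Q. Chen, B. Perthame, Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 20 (2003), 645–668.
- [CLL] D. Crisan, C. Litterer, T. Lyons, Kusuoka–Stroock gradient bounds for the solution of the filtering equation, arXiv:1311.0480.
- [DR] G. De Philippis, F. Rindler, On the structure of $\mathcal A$-free measures and applications, *Ann. of Math.* 184 (2016).
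- [EM] M. Erceg, D. Mitrović, Strong traces to degenerate parabolic equations, arXiv:2008.08307.
- [GH] B. Gess, M. Hofmanová, Well-posedness and regularity for quasilinear degenerate parabolic-hyperbolic SPDE, arXiv:1611.03600.
- [GS] B. Gess, P. E. Souganidis, Stochastic non-isotropic degenerate parabolic-hyperbolic equations, arXiv:1611.01303.
- [GKM] M. Graf, M. Kunzinger, D. Mitrović, Well-posedness theory for degenerate parabolic equations on Riemannian manifolds, arXiv:1612.08195.
- [JP] P.-E. Jabin, B. Perthame, Regularity in kinetic formulations via averaging lemmas, *ESAIM Control Optim. Calc. Var.* 8 (2002).
- [Kr] S. N. Kruzhkov, First order quasilinear equations in several independent variables, *Mat. Sb.* 81 (1970).
- [Ku] S. Kusuoka, Malliavin calculus revisited, *J. Math. Sci. Univ. Tokyo* 10 (2003), 261–277.
- [Le] M. Ledoux, Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space, *Bull. Sci. Math.* 118 (1994).
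- [LPT] P.-L. Lions, B. Perthame, E. Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations, *J. Amer. Math. Soc.* 7 (1994).
- [PS] B. Perthame, P. E. Souganidis, Dissipative and entropy solutions to non-isotropic degenerate parabolic balance laws, *Arch. Ration. Mech. Anal.* 170 (2003).
- [TT] E. Tadmor, T. Tao, Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs, *Comm. Pure Appl. Math.* 60 (2007).
- [Ta] T. Tassa, Uniqueness of piecewise smooth weak solutions of multidimensional degenerate parabolic equations, *J. Math. Anal. Appl.* 210 (1997).
- [VH] A. I. Vol'pert, S. I. Hudjaev, Cauchy's problem for degenerate second order quasilinear parabolic equations, *Mat. Sb.* 78 (1969).
- [WY] Z. Wu, J. Yin, Some properties of functions in $BV_x$ and their applications to the uniqueness of solutions for degenerate quasilinear parabolic equations, *Northeast. Math. J.* 5 (1989).
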